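\documentclass{amsart}
\usepackage{amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Rmix}{R^{\mathrm{mix}}}

\begin{document}
\title{Rigidity of Homogeneous Metrics with Harmonic Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Riemannian metric with harmonic curvature and constant Ricci
eigenvalues is locally a product of Einstein metrics. This proves, in every
dimension, the conjecture that a homogeneous Riemannian manifold with harmonic
curvature has parallel Ricci tensor. The proof is local and applies to other
Codazzi tensors as well. The last section contains some applications, and
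compact irreducible examples with any number of Ricci eigenvalues, all of them
nearly constant.
\end{abstract}

\maketitle

\section{Introduction}

A Codazzi tensor on a Riemannian manifold $(M^n,g)$ is a self-adjoint
$(1,1)$-tensor $T$ such that
\begin{equation*}
(\nabla_XT)(Y)=(\nabla_YT)(X).
\end{equation*}
The metric has \emph{harmonic curvature} if $\Div R=0$. This is the Yang--Mills
equation for the Levi-Civita connection, and it holds exactly when $\Ric$ is a
Codazzi tensor. A general reference is \cite[Chapter 16]{Besse}. All manifolds
below are connected.

The first examples are Einstein metrics and their products, where the factors
may have different Einstein constants. Locally these are all the metrics with
$\nabla\Ric=0$, and we call them \emph{rigid}. There are many other examples.
They include conformally flat metrics of constant scalar curvature and the
compact warped products found by Derdzi\'nski \cite{D1,D2}, see also \cite{DP}.

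No homogeneous example that fails to be rigid has been found, and it is a
conjecture dating from the 1980s that none exists. It is usually credited to
Tricerri and Vanhecke \cite{TV}, see \cite{AB} for a recent statement. Our
purpose is to prove it. The only consequence of homogeneity that we need is that
the Ricci eigenvalues are constant.

\begin{theorem}\label{main}
A Riemannian metric is rigid if and only if it has harmonic curvature and
constant Ricci eigenvalues.
\end{theorem}

Neither compactness nor completeness is assumed, and there is no condition on
the sign of the curvature.

\begin{corollary}\label{hom}
A locally homogeneous, or just curvature homogeneous, Riemannian manifold with
harmonic curvature has parallel Ricci tensor.
\end{corollary}

A number of cases were known. Takagi \cite{Takagi} classified the conformally
flat homogeneous spaces, which covers dimension three. Podest\`a and Spiro
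\cite{PS} treated dimension four, assuming only constant Ricci eigenvalues. Peng
and Qian \cite{PQ} dealt with homogeneous metrics on spheres and projective
spaces. The study of left invariant metrics was begun by D'Atri \cite{DAtri},
and Aberaouze and Boucetta \cite{AB} proved the conjecture for solvable Lie
groups and for Lie groups of dimension at most six. Marshall Reber and Terek
\cite{MT} extended D'Atri's analysis to reductive homogeneous spaces. When
$\sec\geq0$ the conclusion follows from the Bochner formula of Berger and Ebin
\cite{BE}.

Our approach has a parallel in the work of Petersen and Wylie \cite{PW} on gradient
Ricci solitons, $\Ric+\Hess f=\lambda g$. They point out that, for
$TM$-valued $1$-forms, the soliton equation makes $\Ric-\lambda I$ exact, while
harmonic curvature makes it closed. They obtain rigidity of solitons from the
vanishing of the radial curvatures $\sec(\cdot,\nabla f)$, and they compute
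these curvatures from the Riccati equation
\begin{equation}\label{riccati}
\nabla_XS+S\circ S=-R(\cdot,X)X+\nabla_{\cdot}(\nabla_XX),\qquad S=\nabla X,
\end{equation}
with $X=\nabla f$. When the eigenvalues of $\Ric$ are the constants $0$ and
$\lambda$, they test the equation on eigenfields and the derivative terms drop
out. Later developments for solitons can be found in \cite{FG,HLOWZ}.

In the closed case there is no potential function, but the eigenfields of a
Codazzi tensor $T$ with constant eigenvalues can take the place of $\nabla f$.
Accordingly we call $T$ \emph{radially flat} if $\sec(X,Y)=0$ whenever $X$ and
$Y$ are eigenvectors for different eigenvalues. This turns out to be equivalent
to $\nabla T=0$. Theorem \ref{main} is the case $T=\Ric$ of the next result.

\begin{theorem}\label{codazzi}
Assume that $(M^n,g)$, $n\geq2$, satisfies one of the following conditions.
\begin{enumerate}
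\item The curvature is harmonic.
\item $\Ric-\frac{\scal}{2(n-1)}g$ is a Codazzi tensor. For $n\geq4$ this says
that the Weyl tensor is harmonic.
\item $\Ric+\Hess f$ is a Codazzi tensor for some function $f$.
\item $\Hess\, w=\phi\,\Ric+\psi g$ for some functions $w,\phi,\psi$ with $\phi$
nowhere zero.
\end{enumerate}
Then every Codazzi tensor on $M$ with constant eigenvalues is parallel.
\end{theorem}

Condition 4 includes gradient Ricci solitons, as well as quasi-Einstein, static,
and conformally Einstein metrics.

In contrast to the soliton case, the Riccati equation does not give radial
flatness directly. It only shows that the radial curvatures are quadratic in
$\nabla T$, and they can have both signs. The new ingredient is the pointwise
identity
\begin{equation}\label{key}
\sum_{i,j,k}(\Div R)(E_i,E_j,E_k)\,\Gamma_{kij}=\frac32\,|\Rmix|^2 .
\end{equation}
Here $E_i$ is an orthonormal eigenframe for $T$, $\Gamma$ is the part of the
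connection that does not preserve the eigenspaces, and $\Rmix$ is the part of
the curvature tensor that contains the radial curvatures. The other ingredients
are classical, the main one being a theorem of Derdzi\'nski and Shen \cite{DS}.
We include their short proofs.

Finally we show that it is not enough for the eigenvalues to be almost constant,
however many of them there are. For $k=1$ this is due to Derdzi\'nski \cite{D1}.

\begin{theorem}\label{examples}
Let $N_1,\dots,N_k$ be compact Einstein manifolds with positive scalar
curvature. Then $S^1\times N_1\times\dots\times N_k$ carries locally irreducible
metrics $g_\varepsilon$ with harmonic curvature and $k+1$ distinct Ricci
eigenvalues at every point, which converge smoothly to a rigid metric as
$\varepsilon\to0$.
\end{theorem}

\section{Formulas}

In this section $g$ is an arbitrary Riemannian metric and $T$ is a Codazzi
tensor with constant eigenvalues. We describe the connection, then the
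curvature, and last the divergence of the curvature.

Our conventions are $R(X,Y)Z=\nabla^2_{X,Y}Z-\nabla^2_{Y,X}Z$ and
$R(X,Y,Z,W)=g(R(X,Y)Z,W)$. Thus \eqref{riccati} holds for any vector field $X$,
as it is the definition of $R(\cdot,X)X$ written in terms of $S$. The second
Bianchi identity gives
\begin{equation}\label{bianchi}
\begin{split}
(\Div R)(X,Y,Z)&=\sum_a(\nabla_{E_a}R)(X,Y,Z,E_a)\\
&=(\nabla_X\Ric)(Y,Z)-(\nabla_Y\Ric)(X,Z).
\end{split}
\end{equation}

The projections onto the eigenspaces of $T$ are polynomials in $T$, so the
eigenspaces form smooth subbundles. Let $E_i$ be a local orthonormal frame with
$TE_i=\lambda_iE_i$. We write $i\sim j$ if $\lambda_i=\lambda_j$. A triple
$(i,j,k)$ is \emph{spread} if $\lambda_i,\lambda_j,\lambda_k$ are pairwise
distinct. A quadruple $(i,j,k,l)$ is \emph{mixed} if
\begin{equation*}
i\sim l,\qquad j\sim k,\qquad i\not\sim j .
\end{equation*}
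Set $R_{ijkl}=R(E_i,E_j,E_k,E_l)$ and
\begin{equation*}
|\Rmix|^2=\sum_{(i,j,k,l)\ \mathrm{mixed}}R_{ijkl}^2 .
\end{equation*}
The Codazzi equation says that $t_{ijk}=g((\nabla_{E_i}T)E_j,E_k)$ is symmetric
in all three indices. Define
\begin{equation*}
\Gamma_{ijk}=
\begin{cases}
\dfrac{t_{ijk}}{\lambda_j-\lambda_k}&\text{if }j\not\sim k,\\[2mm]
0&\text{if }j\sim k.
\end{cases}
\end{equation*}
Note that $\Gamma_{ijk}=-\Gamma_{ikj}$.

\begin{lemma}\label{connection}
Both $t_{ijk}$ and $\Gamma_{ijk}$ vanish unless $(i,j,k)$ is spread. If
$j\not\sim k$, then $g(\nabla_{E_i}E_j,E_k)=\Gamma_{ijk}$. Given $p\in M$, the
frame can be chosen so that
\begin{equation}\label{frame}
\nabla_{E_i}E_j=\sum_m\Gamma_{ijm}E_m\quad\text{at }p.
\end{equation}
\end{lemma}

\begin{proof}
Differentiating $TE_j=\lambda_jE_j$ gives
\begin{equation*}
t_{ijk}=(\lambda_j-\lambda_k)\,g(\nabla_{E_i}E_j,E_k).
\end{equation*}
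This proves the second claim, and by the symmetry of $t$ also the first.
Projecting $\nabla$ to an eigenbundle gives a metric connection on that bundle.
Choosing in each eigenbundle an orthonormal frame that is parallel at $p$ for
this connection yields \eqref{frame}.
\end{proof}

The next lemma is the theorem of Derdzi\'nski and Shen \cite{DS}.

\begin{lemma}\label{DS}
If $k\not\sim i$ and $k\not\sim j$, then $R_{ijkl}=0$ for all $l$.
\end{lemma}

\begin{proof}
Subtracting a constant multiple of the identity from $T$, we may assume that
$\lambda_k=0$. The Codazzi equation is $d^\nabla T=0$. Applying $d^\nabla$ once
more gives
\begin{equation*}
R(X,Y)TZ+R(Y,Z)TX+R(Z,X)TY=0 .
\end{equation*}
Let $a=R_{ijkl}$, $b=R_{jkil}$, and $c=R_{kijl}$. The components $(i,j,k,l)$,
$(k,l,i,j)$, and $(l,k,j,i)$ of this identity are
\begin{equation*}
\lambda_ib+\lambda_jc=0,\qquad
\lambda_ia+\lambda_lc=0,\qquad
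\lambda_ja+\lambda_lb=0 .
\end{equation*}
Multiply these by $-\lambda_l$, $\lambda_j$, and $\lambda_i$ respectively and
add. The result is $2\lambda_i\lambda_ja=0$, and $\lambda_i\lambda_j\neq0$ by
assumption.
\end{proof}

\begin{corollary}\label{blocks}
The curvature has the following properties.
\begin{enumerate}
\item If $R_{ijkl}\neq0$, then $\{\lambda_i,\lambda_j\}=\{\lambda_k,\lambda_l\}$.
In particular $R_{ijkl}=0$ when $(i,j,k)$ is spread.
\item If $(i,j,k,l)$ is mixed, then $R_{ijkl}=R_{ikjl}=R_{ljki}$.
\item If $j\not\sim k$, then $\Ric(E_j,E_k)=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
By the symmetries of $R$, any of the four indices can play the role of $k$ in
Lemma \ref{DS}. This gives (1). For a mixed quadruple (1) shows that
$R_{jkil}=0$, so the first Bianchi identity becomes $R_{ijkl}=R_{ikjl}$. The
equality $R_{ikjl}=R_{ljki}$ holds for any curvature tensor. Finally, if
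$j\not\sim k$, then (1) shows that every term of
$\Ric(E_j,E_k)=\sum_aR_{ajka}$ is zero.
\end{proof}

We now compute the radial curvatures. For a mixed quadruple let
\begin{equation*}
Q_{ijkl}=\sum_m\Gamma_{ijm}\Gamma_{klm}
=\sum_{m\not\sim i,\,m\not\sim j}
\frac{t_{ijm}\,t_{klm}}{(\lambda_i-\lambda_m)(\lambda_j-\lambda_m)} .
\end{equation*}
For sectional curvatures the following formula is familiar from the proof of
Cartan's identity for isoparametric hypersurfaces. For invariant Codazzi tensors
compare \cite{DAtri,MT}. We derive it from \eqref{riccati}, a form of which appears in \cite{PW}.

\begin{lemma}\label{radial}
If $(i,j,k,l)$ is mixed, then $R_{ijkl}=Q_{ijkl}+Q_{ikjl}$. Consequently
\begin{equation}\label{half}
\sum_{(i,j,k,l)\ \mathrm{mixed}}R_{ijkl}\,Q_{ijkl}=\frac12|\Rmix|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Use a frame that satisfies \eqref{frame} at $p$. Let $X$ and $Y$ be linear
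combinations of the $E_i$ with constant coefficients such that $TX=\lambda X$,
$TY=\mu Y$, and $\lambda\neq\mu$. Put $S=\nabla X$. Lemma \ref{connection} shows
that
\begin{equation*}
g(SY,Y)=0,\qquad g(\nabla_XX,Y)=0
\end{equation*}
near $p$, and that $\nabla_XX=0$ at $p$. Differentiate the first equation along
$X$ and the second along $Y$. At $p$ we get
\begin{align*}
g((\nabla_XS)Y,Y)&=-g(S\nabla_XY,Y)-g(SY,\nabla_XY),\\
g(\nabla_Y\nabla_XX,Y)&=0 .
\end{align*}
So the Riccati equation \eqref{riccati} reduces to
\begin{equation*}
R(Y,X,X,Y)=g(S\nabla_XY,Y)+g(SY,\nabla_XY)-g(S^2Y,Y).
\end{equation*}
Let $t_m=g((\nabla_XT)Y,E_m)$, where $m$ runs over the indices with
$\lambda_m\neq\lambda,\mu$. At $p$ we have
\begin{equation*}
\nabla_XY=\sum_m\frac{t_m}{\mu-\lambda_m}E_m,\qquad
SY=\sum_m\frac{t_m}{\lambda-\lambda_m}E_m,\qquad
g(SE_m,Y)=\frac{t_m}{\lambda-\mu}.
\end{equation*}
Therefore
\begin{align*}
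R(Y,X,X,Y)
&=\sum_m\frac{t_m^2}{\lambda-\mu}
\left(\frac1{\mu-\lambda_m}-\frac1{\lambda-\lambda_m}\right)
+\sum_m\frac{t_m^2}{(\lambda-\lambda_m)(\mu-\lambda_m)}\\
&=2\sum_m\frac{t_m^2}{(\lambda-\lambda_m)(\mu-\lambda_m)} .
\end{align*}
This says that the two sides of the first claim, viewed as multilinear forms,
agree on $(X,Y,Y,X)$. Each side is symmetric in $i,l$ and symmetric in $j,k$. For
the left side this is Corollary \ref{blocks}(2), and for the right side it is
clear from the symmetry of $t$. Hence the two sides are equal by polarization.

To obtain \eqref{half}, multiply the first claim by $R_{ijkl}=R_{ikjl}$ and sum
over all mixed quadruples.
\end{proof}

A weighted sum of the radial curvatures recovers $\nabla T$. This is the
formula of Berger and Ebin \cite{BE} in the case of constant eigenvalues.

\begin{corollary}\label{bochner}
We have
\begin{equation*}
\sum_{i,j}(\lambda_i-\lambda_j)^2R_{ijji}=-2|\nabla T|^2 .
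\end{equation*}
\end{corollary}

\begin{proof}
By Lemma \ref{radial} the left side equals
\begin{equation*}
2\sum_{(i,j,k)\ \mathrm{spread}}t_{ijk}^2\,
\frac{(\lambda_i-\lambda_j)^2}{(\lambda_i-\lambda_k)(\lambda_j-\lambda_k)} .
\end{equation*}
Since $t$ is symmetric, the fraction may be averaged over cyclic permutations of
$i,j,k$. Put $x=\lambda_i-\lambda_j$, $y=\lambda_j-\lambda_k$, and
$z=\lambda_k-\lambda_i$. The average is $-(x^3+y^3+z^3)/(3xyz)$, which is $-1$
because $x+y+z=0$.
\end{proof}

We can now prove \eqref{key}. The point is that on spread triples $\Div R$ can
be computed without differentiating any nonzero component of $R$.

\begin{lemma}\label{keylemma}
A Codazzi tensor with constant eigenvalues satisfies
\begin{equation*}
\sum_{i,j,k}(\Div R)(E_i,E_j,E_k)\,\Gamma_{kij}=\frac32\,|\Rmix|^2 .
\end{equation*}
\end{lemma}

\begin{proof}
Both sides are independent of the eigenframe, so we may assume \eqref{frame} at
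$p$. Only spread triples contribute to the left side. For such a triple the
functions $R_{ijka}$ vanish identically by Corollary \ref{blocks}(1). Moreover
$\nabla_{E_a}E_a=0$ at $p$. Thus at $p$
\begin{equation*}
(\Div R)(E_i,E_j,E_k)=-\sum_{a,m}
\left(\Gamma_{aim}R_{mjka}+\Gamma_{ajm}R_{imka}+\Gamma_{akm}R_{ijma}\right).
\end{equation*}
The left side of the lemma is then $A+B+C$, where
\begin{align*}
A&=-\sum\Gamma_{kij}\Gamma_{aim}R_{mjka},\\
B&=-\sum\Gamma_{kij}\Gamma_{ajm}R_{imka},\\
C&=-\sum\Gamma_{kij}\Gamma_{akm}R_{ijma},
\end{align*}
and the sums are over all five indices. We show that each of them is
$\frac12|\Rmix|^2$.

In a nonzero term of $A$ we have $j\not\sim k$. Corollary \ref{blocks}(1) then
forces $m\sim k$ and $a\sim j$, so $(k,j,a,m)$ is mixed. For such indices
Corollary \ref{blocks}(2) gives $R_{mjka}=-R_{mjak}=-R_{kjam}$, while
\begin{equation*}
\sum_i\Gamma_{kij}\Gamma_{aim}=\sum_i\Gamma_{kji}\Gamma_{ami}=Q_{kjam}.
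\end{equation*}
By \eqref{half} it follows that
\begin{equation*}
A=\sum_{(k,j,a,m)\ \mathrm{mixed}}R_{kjam}Q_{kjam}=\frac12|\Rmix|^2 .
\end{equation*}

Exchanging the names of $i$ and $j$ in $B$, and using
$\Gamma_{kji}=-\Gamma_{kij}$ and $R_{jmka}=-R_{mjka}$, shows that $B=A$.

In a nonzero term of $C$ we have $i\not\sim j$, so by Corollary \ref{blocks}(1)
exactly one of $(i,j,m,a)$ and $(i,j,a,m)$ is mixed. In the second case we
exchange the names of $a$ and $m$. This gives
\begin{equation*}
C=-\sum_{(i,j,m,a)\ \mathrm{mixed}}R_{ijma}
\sum_k\Gamma_{kij}\left(\Gamma_{akm}-\Gamma_{mka}\right).
\end{equation*}
Here $\lambda_a=\lambda_i$ and $\lambda_m=\lambda_j$, and only those $k$ with
$\lambda_k\neq\lambda_i,\lambda_j$ contribute. For these
\begin{align*}
\Gamma_{kij}\left(\Gamma_{akm}-\Gamma_{mka}\right)
&=\frac{t_{ijk}\,t_{mak}}{\lambda_i-\lambda_j}
\left(\frac1{\lambda_k-\lambda_j}-\frac1{\lambda_k-\lambda_i}\right)\\
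&=-\frac{t_{ijk}\,t_{mak}}{(\lambda_i-\lambda_k)(\lambda_j-\lambda_k)} .
\end{align*}
The inner sum is therefore $-Q_{ijma}$, and \eqref{half} gives
$C=\frac12|\Rmix|^2$.
\end{proof}

\section{Characterizing Rigidity}

We first record what the formulas say on an arbitrary Riemannian manifold.

\begin{proposition}\label{equivalent}
For a Codazzi tensor $T$ with constant eigenvalues the following are equivalent.
\begin{enumerate}
\item $T$ is parallel.
\item $T$ is radially flat.
\item $(\Div R)(X,Y,Z)=0$ whenever $X,Y,Z$ are eigenvectors of $T$ for three
pairwise distinct eigenvalues.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume (3). As $\Gamma_{kij}=0$ unless $(i,j,k)$ is spread, the left side in
Lemma \ref{keylemma} is zero. So $\Rmix=0$, which gives (2).

Corollary \ref{bochner} shows that (2) implies (1).

If (1) holds, then the eigenbundles are parallel. By Corollary \ref{blocks}(3)
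they are mutually orthogonal with respect to $\Ric$, and hence also with respect
to each $\nabla_X\Ric$. Now (3) follows from \eqref{bianchi}.
\end{proof}

It remains to check the third condition in the cases of interest.

\begin{proposition}\label{general}
Suppose that there are a vector field $V$ and $1$-forms $\alpha,\beta$ with
\begin{equation}\label{form}
\begin{split}
(\Div R)(X,Y,Z)={}&R(X,Y,Z,V)+\alpha(X)g(Y,Z)-\alpha(Y)g(X,Z)\\
&+\beta(X)\Ric(Y,Z)-\beta(Y)\Ric(X,Z).
\end{split}
\end{equation}
Then every Codazzi tensor with constant eigenvalues is parallel.
\end{proposition}

\begin{proof}
Let $X,Y,Z$ be eigenvectors for three pairwise distinct eigenvalues. The
curvature term on the right vanishes by Corollary \ref{blocks}(1), the metric
terms by orthogonality, and the Ricci terms by Corollary \ref{blocks}(3). So
Proposition \ref{equivalent} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{codazzi}]
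In each case we verify \eqref{form}, using \eqref{bianchi} and the identity
\begin{equation*}
(\nabla_X\Hess f)(Y,Z)-(\nabla_Y\Hess f)(X,Z)=-R(X,Y,Z,\nabla f).
\end{equation*}

1: Take $V=0$ and $\alpha=\beta=0$.

2: Take $V=0$, $\alpha=\frac{1}{2(n-1)}d\,\scal$, and $\beta=0$.

3: Take $V=\nabla f$ and $\alpha=\beta=0$.

4: Apply $d^\nabla$ to the equation and divide by $\phi$. This gives
\eqref{form} with $V=-\nabla w/\phi$, $\alpha=-d\psi/\phi$, and
$\beta=-d\phi/\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{hom}]
If the curvature is harmonic, then $\Ric$ is a Codazzi tensor by
\eqref{bianchi}. If in addition its eigenvalues are constant, then it is
parallel by Proposition \ref{general}. The local de Rham theorem splits the
metric along the Ricci eigenbundles, and each factor is Einstein. Conversely, a
parallel Ricci tensor is Codazzi and has constant eigenvalues.

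On a curvature homogeneous manifold any two tangent spaces are related by a
linear isometry that preserves $R$. The Ricci eigenvalues are therefore
constant, and the corollary follows.
\end{proof}

This reduces the homogeneous classification problem to the Einstein case.

\begin{corollary}
A simply connected homogeneous Riemannian manifold has harmonic curvature if and
only if it is a Riemannian product of homogeneous Einstein manifolds.
\end{corollary}

\begin{proof}
Such products clearly have harmonic curvature. In the other direction, $\Ric$ is
parallel and the manifold is complete, so de Rham's theorem writes it as a
product of Einstein manifolds with distinct Einstein constants. Isometries
preserve the Ricci eigenbundles and hence act factor by factor. Thus every
factor is homogeneous.
\end{proof}

\section{Further Results}

We give three applications and then construct the examples. The first
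application is the weighted version of Theorem \ref{main}, in which gradient
solitons replace Einstein metrics.

\begin{theorem}
If $\Ric+\Hess f$ is a Codazzi tensor with constant eigenvalues, then $(M,g)$ is
locally a product of gradient Ricci solitons, and $f$ is the sum of their
potential functions.
\end{theorem}

\begin{proof}
By condition 3 in Theorem \ref{codazzi} the tensor $T=\Ric+\Hess f$ is parallel,
so the metric splits locally along its eigenbundles. Both $T$ and $\Ric$ are
block diagonal for this splitting, and hence so is $\Hess f$. It follows that
$f$ is locally a sum of functions on the factors. On the factor that belongs to
the eigenvalue $\lambda$ we have $\Ric+\Hess f=\lambda g$.
\end{proof}

The second concerns submanifolds.

\begin{corollary}
Let $M$ be a submanifold of a space of constant curvature whose induced metric
satisfies one of the conditions in Theorem \ref{codazzi}. If $\xi$ is a parallel
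normal field with constant principal curvatures, then its shape operator is
parallel.
\end{corollary}

\begin{proof}
In a space of constant curvature the shape operator of a parallel normal field
is a Codazzi tensor.
\end{proof}

The third is an estimate that holds for every metric. Norms are computed by
summing the squares of all components in an orthonormal frame.

\begin{proposition}
Let $T$ be a Codazzi tensor with constant eigenvalues
$\lambda_1,\dots,\lambda_n$, not all equal, and let $\delta$ be the smallest
distance between two distinct ones. Then
\begin{equation*}
|\nabla T|^3\leq\frac{\Lambda}{6\delta}\,|\Div R|,
\qquad\text{where }\Lambda=\sum_{i,j}(\lambda_i-\lambda_j)^4 .
\end{equation*}
\end{proposition}

\begin{proof}
Corollary \ref{bochner} and the Cauchy--Schwarz inequality give
$4|\nabla T|^4\leq\Lambda|\Rmix|^2$. Since $|\Gamma|\leq|\nabla T|/\delta$,
Lemma \ref{keylemma} gives $|\Rmix|^2\leq\frac{2}{3\delta}|\Div R|\,|\nabla T|$.
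\end{proof}

The examples are multiply warped products over a circle. Multiply warped metrics
with harmonic curvature and one dimensional fibers were studied in \cite{DP}.
Here the fibers have positive Ricci curvature, which makes the warping functions
oscillate, and we adjust the sizes of the fibers so that the oscillations have a
common period.

\begin{proof}[Proof of Theorem \ref{examples}]
Scale the metric $g_i$ on $N_i$ so that its Einstein constant is $1$, and let
$n_i=\dim N_i$. Consider
\begin{equation*}
g=dr^2+\sum_{i=1}^ke^{2u_i(r)}g_i,\qquad v_i=u_i',\qquad H=\sum_jn_jv_j .
\end{equation*}
The Ricci eigenvalues on $\partial_r$ and on $TN_i$ are
\begin{equation*}
\mu_0=-H'-\sum_jn_jv_j^2,\qquad \mu_i=e^{-2u_i}-v_i'-Hv_i .
\end{equation*}
For $X,Y$ tangent to $N_i$ we have $\nabla_X\partial_r=v_iX$ and
\begin{equation*}
(\nabla_{\partial_r}\Ric)(X,Y)=\mu_i'\,g(X,Y),\qquad
(\nabla_X\Ric)(\partial_r,Y)=(\mu_0-\mu_i)v_i\,g(X,Y).
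\end{equation*}
Up to the symmetry of $\Ric$, the only other component of $\nabla\Ric$ that can
be nonzero is $(\nabla_{\partial_r}\Ric)(\partial_r,\partial_r)$. So the
curvature is harmonic if and only if $\mu_i'=(\mu_0-\mu_i)v_i$ for
$i=1,\dots,k$, that is,
\begin{equation*}
v_i''+(H+v_i)v_i'+\Big(e^{-2u_i}+Hv_i-\sum_jn_jv_j^2\Big)v_i=0 .
\end{equation*}
We look for solutions with $v_i=\varepsilon w_i$. Writing $h=\sum_jn_jw_j$, it
suffices to solve
\begin{equation}\label{ode}
\begin{gathered}
u_i'=\varepsilon w_i,\\
w_i''+\varepsilon(h+w_i)w_i'
+\Big(e^{-2u_i}+\varepsilon^2hw_i-\varepsilon^2\sum_jn_jw_j^2\Big)w_i=0 .
\end{gathered}
\end{equation}
Take the initial values $u_i(0)=-\log c_i$, $w_i(0)=0$, and $w_i'(0)=1$.

For $\varepsilon=0$ the solution has $w_i=\sin(c_ir)/c_i$. Hence the map
\begin{equation*}
F(\varepsilon,c)=(w_1(\pi),\dots,w_k(\pi))
\end{equation*}
is defined and smooth near $\varepsilon=0$, $c=(1,2,\dots,k)$. At this point
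$F=0$, and $\partial F/\partial c$ is diagonal with entries $(-1)^i\pi/i$. The
implicit function theorem gives $c(\varepsilon)$ with
$F(\varepsilon,c(\varepsilon))=0$ for small $\varepsilon$.

The system \eqref{ode} is invariant under the reflection
\begin{equation*}
(u(r),w(r))\longmapsto(u(2r_0-r),-w(2r_0-r)).
\end{equation*}
If $w(r_0)=0$, this reflection preserves the initial values $(u,w,w')$ at $r_0$,
and so it preserves the solution. Using $r_0=0$ and $r_0=\pi$ we see that our
solution extends to $\mathbb{R}$ with period $2\pi$. It defines a metric
$g_\varepsilon$ with harmonic curvature on
$S^1\times N_1\times\dots\times N_k$. As $\varepsilon\to0$ these metrics
converge smoothly to the product $dr^2+\sum_i i^{-2}g_i$, whose Ricci
eigenvalues are $0,1,4,\dots,k^2$. In particular $\mu_0,\dots,\mu_k$ are
everywhere distinct when $\varepsilon$ is small.

Finally let $\varepsilon\neq0$ be small, and suppose that $TM=D\oplus D^\perp$
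is a parallel splitting over a connected open set. Such a splitting is invariant
under $\Ric$. As $\mu_0$ is a simple eigenvalue, $\partial_r$ lies in one of the
summands, say in $D$. Then $v_iX=\nabla_X\partial_r$ lies in $D$ for all $X$
tangent to $N_i$. Each $v_i$ is analytic and $v_i'(0)=\varepsilon$, so its zeros
are isolated. Thus $D=TM$, and $g_\varepsilon$ is locally irreducible.
\end{proof}

\end{document}
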